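\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Finite time blow up solutions]{On the structure of finite time blow up solutions to the mass critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an $H^1$ solution of the focusing mass critical nonlinear Schr\"odinger equation which blows up in finite time, we show that the mass density has a unique limit. Moreover, the solution converges strongly in $L^2$ away from finitely many points, each of which absorbs at least the mass of the ground state. This proves a conjecture of Merle and Rapha\"el in every dimension. We also show that negative energy always forces blow up in finite time.
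\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$, $q=2+4/d$, and let $u\in C([0,T);H^1(\R^d))$ solve
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|^{q-2}u=0,
\end{equation}
with $T\in(0,\infty]$ maximal. The mass and the energy,
\[M=\int|u|^2,\qquad E=\int\frac12|\nabla u|^2-\frac1q|u|^q,\]
are conserved, and $\|\nabla u(t)\|_2\to\infty$ as $t\to T$ if $T<\infty$; see \cite{Caz}. Let $Q\in H^1$ be the positive radial solution of $\Delta Q-Q+Q^{q-1}=0$, and put $M_Q=\int Q^2$.

Suppose $T<\infty$ and consider the measures
\[\mu_t:=|u(t,x)|^2dx.\]
Along a sequence $t\to T$ they converge on compact sets to a Radon measure $\mu$. The following concentration property is classical \cite{MT,Wei,HK}.

\begin{thm}\label{known}
There are points $x(t)$ such that $\liminf_{t\to T}\mu_t(B_R(x(t)))\geq M_Q$ for every $R>0$.
\end{thm}

This statement gives no control on the motion of $x(t)$. The concentration points might oscillate or run off to infinity, and different sequences of times might give different measures $\mu$. Our first result excludes this.

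\begin{thm}\label{main 1}
If $T<\infty$, there is a measure $\mu$ of total mass $M$ such that $\int\zeta\,d\mu_t\to\int\zeta\,d\mu$ as $t\to T$, for every bounded continuous function $\zeta$.
\end{thm}

The second result describes $\mu$, and the behavior of $u$ away from its atoms.

\begin{thm}\label{main 2}
If $T<\infty$, there are points $a_1,\dots,a_L\in\R^d$, with $1\leq L\leq M/M_Q$, and a function $u^\ast\in L^2(\R^d)$ such that
\begin{itemize}
\item[(i)] for every $R>0$, $u(t)\to u^\ast$ in $L^2\big(\R^d\setminus\bigcup_iB_R(a_i)\big)$ as $t\to T$;
\item[(ii)] $\mu=|u^\ast|^2dx+\sum_{i=1}^Lm_i\delta_{a_i}$, where $m_i\geq M_Q$ for every $i$.
\end{itemize}
\end{thm}

Theorems \ref{main 1} and \ref{main 2} together are the conjecture of Merle and Rapha\"el \cite{MR2}, often called the mass quantization conjecture. They proved it for $M$ slightly larger than $M_Q$, in the dimensions where a certain spectral property holds. For large data, Nawa \cite{Nawa} found Dirac masses in $\mu$ along suitable sequences of times. Solutions with the conjectured behavior are constructed in \cite{Merle,BW,Fan,MaR}. They show that every $L$ occurs, and that both $m_i=M_Q$ and $m_i>M_Q$ occur. We do not determine the possible values of $m_i$, nor the shape of $u$ near $a_i$.

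The estimate which prevents mass from escaping to infinity also gives our last result.

\begin{thm}\label{main 3}
If $E<0$, then $T<\infty$.
\end{thm}

This is known for data with finite variance \cite{Glassey}, for radial data and for $d=1$ \cite{OT1,OT2}, under mixed assumptions of these two types \cite{Martel}, and for mass close to $M_Q$ \cite{MR1}. For general data, the results of \cite{Nawa,DWZ} leave open the possibility of blow up in infinite time. We know of no earlier proof of Theorems \ref{main 1}--\ref{main 3} without restrictions on the data.

The idea of the proof of Theorem \ref{main 1} comes from K. Wang's work \cite{Wang} on the Allen--Cahn equation in $\R^2$. Following \cite{Smy}, he writes the divergence free stress tensor in terms of the Hessian of a function $U$. The Modica inequality makes $U$ convex, and convexity makes the blowing down limit unique. We apply this construction in the plane $(t,x_1)$, after integrating the conservation laws of \eqref{NLS} in the other variables. (For related uses of these conservation laws, see \cite{PV,Serre}.) The focusing term destroys the convexity of $U$ in $t$. However, convexity survives up to a harmless error in any slab which carries little mass. A maximum principle selects such slabs automatically, so we never have to follow the concentration points.

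We also use the truncated virial argument of \cite{OT1,OT2}, the sup-convolution from the theory of viscosity solutions \cite{CIL}, and phase space cut-offs of the kind used in $N$-body scattering \cite{DG}. The sharp constant $M_Q$ comes from Dodson's theorem \cite{Dodson}.

Throughout, $\cL=i\partial_t+\Delta$, and $q'$ is the exponent dual to $q$. Mixed norms are taken first in space and then in time. For a time interval $I$, we abbreviate $L^q(I\times\R^d)$ to $L^q(I)$.

Section 2 contains the proofs of Theorems \ref{main 1} and \ref{main 3}, and Section 3 that of Theorem \ref{main 2}.

\section{Uniqueness of the limit measure}

Put
\[\rho=|u|^2,\qquad j=2\,\mathrm{Im}(\bar u\nabla u),\qquad \Pi_k=4|\partial_ku|^2-\frac4{d+2}|u|^q,\]
so that $\sum_k\int\Pi_k=8E$. For a Lipschitz function $\phi$ on $\R$, define
\[V_\phi(t):=\int_0^t\int\phi'(x_1)j_1.\]
Since $\rho_t+\mathrm{div}\,j=0$,
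\begin{equation}\label{mass}
V_\phi(t)=\int\phi(x_1)\big(\rho(t)-\rho(0)\big)\quad\mbox{if $\phi$ is bounded}.
\end{equation}
If $\phi''\in C_c^\infty(\R)$, the local conservation of momentum gives the virial identity
\begin{equation}\label{virial}
V_\phi''=\int\phi''(x_1)\Pi_1-\phi''''(x_1)\rho,
\end{equation}
which holds for $H^1$ solutions (see \cite{OT1,Caz}). Everything said about $x_1$ applies equally to any other direction.

The potential is
\[U(t,y):=\int\big(|x_1-y|-|x_1|\big)\rho(t,x)\,dx+V_{|\cdot|}(t).\]
If $\langle\cdot\rangle$ denotes the integral over the hyperplane $\{x_1=y\}$, then \eqref{mass} and \eqref{virial} say that, in the sense of distributions,
\begin{equation}\label{hessian}
\nabla^2_{t,y}U=2\begin{bmatrix}\langle\Pi_1\rangle-\langle\rho\rangle_{yy}&-\langle j_1\rangle\\-\langle j_1\rangle&\langle\rho\rangle\end{bmatrix}.
\end{equation}
For each $t$, the function $U(t,\cdot)$ is convex and $M$-Lipschitz.

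Recall the Strichartz estimate \cite{Caz}. If $w\in C(I;L^2)$ and $\cL w=f+g$ on a compact interval $I$, then
\begin{equation}\label{Str}
\|w\|_{L^\infty L^2}+\|w\|_{L^q(I)}\leq C_0\Big(\inf_I\|w(t)\|_2+\|f\|_{L^{q'}(I)}+\|g\|_{L^1L^2}\Big),
\end{equation}
where $C_0$ depends only on $d$.

The following lemma replaces the Modica inequality. Its point is that only the derivative $\partial_1u$ appears on the right hand side.

\begin{lem}\label{slab}
Let $\eps\in(0,1)$ be small, depending only on $d$, and put $m_0=\eps^{2q-2}$. Let $\eta=\eta(x_1)$ take values in $[0,2]$ and have Lipschitz constant at most $1/\ell$. Let $I\subset[0,T)$ be a compact interval such that $\mu_t(\{\eta>0\})\leq m_0$ for all $t\in I$. Then
\begin{equation}\label{slab 1}
\int_I\int\eta^4|u|^q\leq\frac{\eps^q}2+C(d)\Big(\frac1\ell\int_I\|\eta^2\partial_1u\|_2\,dt+\frac{|I|}{\ell^2}\Big).
\end{equation}
Consequently,
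\begin{align}
\int_I\int\eta^4|u|^q&\leq1+\int_I\int\eta^4|\partial_1u|^2+C(d)\ell^{-2}|I|,\label{slab 2}\\
\int_I\int\eta^4\Pi_1&\geq2\int_I\int\eta^4|\partial_1u|^2-2-C(d)\ell^{-2}|I|.\label{slab 3}
\end{align}
\end{lem}

\begin{proof}
Denote the bracket in \eqref{slab 1} by $Y$. For $n\geq0$ put
\[\Omega_n=\{\eta>2^{-n}\},\qquad Z_n=\int_I\int_{\Omega_n}|u|^q.\]
By the Sobolev inequality, $\sup_nZ_n<\infty$. The distance from $\Omega_n$ to the complement of $\Omega_{n+1}$ is at least $2^{-n-1}\ell$. So there is a smooth function $\chi_n(x_1)$ with
\[1_{\Omega_n}\leq\chi_n\leq1_{\Omega_{n+1}},\qquad|\chi_n'|\leq C2^n\ell^{-1},\qquad|\chi_n''|\leq C4^n\ell^{-2}.\]
We have
\[\cL(\chi_nu)=-\chi_n|u|^{q-2}u+g_n,\qquad g_n=2\chi_n'\partial_1u+\chi_n''u.\]
On $\Omega_{n+1}$ we have $\eta^2\geq4^{-n-1}$, and the mass there is at most $1$. Hence
\[Y_n:=\int_I\|g_n\|_2\,dt\leq C(d)8^nY.\]

Cut $I$ into at most $1+\eps^{-q}Z_{n+1}+\eps^{1-q}Y_n$ intervals $I'$, on each of which
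\[\|u\|_{L^q(I'\times\Omega_{n+1})}\leq\eps,\qquad\int_{I'}\|g_n\|_2\,dt\leq\eps^{q-1}.\]
Since $(q-1)q'=q$ and $\|\chi_nu(t)\|_2\leq\eps^{q-1}$, \eqref{Str} gives $\|\chi_nu\|_{L^q(I')}\leq3C_0\eps^{q-1}$. Summing the $q$-th powers, we get
\[Z_n\leq\vartheta\,(\eps^q+Z_{n+1}+\eps Y_n),\qquad\vartheta:=(3C_0)^q\eps^{q(q-2)}.\]
Take $\eps$ so small that $\vartheta\leq1/64$. Then the finite number $Z=\sum_n16^{-n}Z_n$ satisfies
\[Z\leq\frac Z4+\frac{\eps^q}{60}+C(d)Y.\]
Because $\eta^4\leq16\sum_n16^{-n}1_{\Omega_n}$, this proves \eqref{slab 1}. Young's inequality then gives \eqref{slab 2}, and \eqref{slab 3} follows since $4/(d+2)\leq2$.
\end{proof}

From now on $\eps$ and $m_0$ are fixed. We also require that $C_1\eps^{q-2}\leq1/2$, where $C_1$ is the constant in \eqref{iteration} below. It depends only on $d$, and not on $\eps$.

The next lemma contains Theorem \ref{main 3}.

\begin{lem}\label{tight}
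Suppose that $T<\infty$ or $E<0$. Then $T<\infty$, and the following hold.
\begin{itemize}
\item[(i)] $\sup_{t<T}\mu_t(\R^d\setminus B_R(0))\to0$ as $R\to\infty$.
\item[(ii)] If $\phi$ is Lipschitz, and affine near $+\infty$ and near $-\infty$, then $V_\phi$ is bounded on $[0,T)$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a smooth even function $\eta_0:\R\to[0,2]$ such that
\[\eta_0=0\mbox{ on }[0,1],\quad\eta_0\leq1\mbox{ on }[1,2],\quad\eta_0\geq1\mbox{ on }[2,3],\quad\eta_0=1\mbox{ on }[3,\infty),\]
and $\int_0^3(1-\eta_0^4)=0$. Let $\phi_0''=1-\eta_0^4$ with $\phi_0(0)=\phi_0'(0)=0$. Then $\phi_0$ is even and equals $y^2/2$ on $[0,1]$. It is nondecreasing on $[0,\infty)$ and constant on $[3,\infty)$. Put
\[W(t)=\sum_{k=1}^d\int R^2\phi_0(x_k/R)\rho(t),\qquad K_R=\R^d\setminus[-R,R]^d.\]
Then $\mu_t(K_R)\leq2R^{-2}W(t)$. By dominated convergence, $W(0)=o(R^2)$ and $W'(0)=o(R)$ as $R\to\infty$. By \eqref{virial},
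\[W''=8E-\sum_k\int\eta_0(x_k/R)^4\,\Pi_k+O(R^{-2}).\]

As long as $\mu_t(K_R)$ stays below $m_0$, we can apply \eqref{slab 3} on $[0,t]$ in each coordinate direction. This gives
\begin{equation}\label{W 1}
W'(t)+2\sum_k\int_0^t\int\eta_0(x_k/R)^4|\partial_ku|^2\leq W'(0)+2d+(8E+CR^{-2})t,
\end{equation}
with $C$ independent of $R$ and $t$. Hence
\begin{equation}\label{W 2}
W(t)\leq W(0)+(W'(0)+2d)t+(4E+CR^{-2})t^2.
\end{equation}
If $T<\infty$, or if $E<0$, the supremum of the right hand side over $[0,T)$ is $o(R^2)$. By continuity, for all large $R$ both inequalities therefore hold on the whole of $[0,T)$, and (i) follows. If $E<0$, the right hand side of \eqref{W 2} is negative for large $t$. Since $W\geq0$, we get $T<\infty$.

Fix a large $R$. Integrate \eqref{W 1} over $t\in(0,T)$ and use $W\geq0$. Then do the same with \eqref{slab 2}, taken on $[0,t]$. We obtain
\begin{equation}\label{far}
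\int_0^T(T-t)\int_{\{|x_1|\geq3R\}}\big(|\partial_1u|^2+|u|^q\big)\,dx\,dt<\infty.
\end{equation}
Given $\phi$ as in (ii), choose a smooth $\Theta$ which vanishes on $[-3R,3R]$ and is affine near $\pm\infty$, with the same slopes as $\phi$. Then $V_{\phi-\Theta}$ is bounded by \eqref{mass}. By \eqref{virial} and \eqref{far}, $(T-t)V_\Theta''$ is integrable, so $V_\Theta$ is bounded too.
\end{proof}

In the rest of the paper $T<\infty$. By Lemma \ref{tight}, $U(\cdot,y)$ is bounded for every $y$.

Fix a smooth even function $\eta:\R\to[0,2]$, supported in $[-1,1]$, with $\int\eta^4=2$. The function $\varphi=|\cdot|\ast\frac12\eta^4$ is convex, $\varphi''=\eta^4$, and $\varphi(z)=|z|$ for $|z|\geq1$. Given $y_0\in\R$ and $\lambda\geq1$, put $\ell=m_0/(9\lambda)$ and
\begin{align*}
U^\ell(t,y)&:=\int\Big[\ell\varphi\Big(\frac{x_1-y}\ell\Big)-|x_1|\Big]\rho(t,x)\,dx+V_{|\cdot|}(t),\\
G(t,y)&:=U^\ell(t,y)-\lambda(y-y_0)^2,\qquad h(t):=\max_yG(t,y).
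\end{align*}
Thus $U^\ell$ is a mollification of $U$ in $y$. Since $U(t,\cdot)$ is $M$-Lipschitz,
\begin{equation}\label{close}
|h(t)-U(t,y_0)|\leq M\ell+\frac{M^2}{4\lambda}.
\end{equation}

\begin{lem}\label{maximum}
There are $\tau>0$ and $C_\lambda$ such that, whenever $0\leq t_1<t_2<T$ and $t_2-t_1\leq\tau$,
\[\max_{[t_1,t_2]}h\leq\max\{h(t_1),h(t_2)\}+C_\lambda(t_2-t_1).\]
\end{lem}

\begin{proof}
Let $(t_\ast,y_\ast)$ maximize $G$ on $[t_1,t_2]\times\R$. We may assume $t_1<t_\ast<t_2$, so that $\partial_tU^\ell(t_\ast,y_\ast)=0$. For $t\in[t_\ast,t_2]$ put
\[D(t)=G(t_\ast,y_\ast)-G(t,y_\ast),\qquad m(t)=\mu_t(\{|x_1-y_\ast|\leq\ell\}).\]
By maximality, $G(t,y_\ast\pm3\ell)\leq G(t,y_\ast)+D(t)$. Adding these two inequalities gives
\[U^\ell(t,y_\ast+3\ell)+U^\ell(t,y_\ast-3\ell)-2U^\ell(t,y_\ast)\leq18\lambda\ell^2+2D(t).\]
The function $\varphi(z+3)+\varphi(z-3)-2\varphi(z)$ is nonnegative, and it is at least $4$ on $[-1,1]$. So the left hand side is at least $4\ell m(t)$, and
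\begin{equation}\label{small mass}
m(t)\leq\frac{m_0}2+\frac{D(t)}{2\ell}.
\end{equation}
In particular $m(t_\ast)\leq m_0/2$.

Let $[t_\ast,t']$ be the largest subinterval of $[t_\ast,t_2]$ on which $m\leq m_0$. We have $\partial_tU^\ell(\cdot,y_\ast)=V_\phi'$ with $\phi=\ell\varphi((\cdot-y_\ast)/\ell)$. Hence \eqref{virial} and \eqref{slab 3} show that
\[\partial_tU^\ell(t,y_\ast)\geq-C_\lambda\quad\mbox{on }[t_\ast,t'],\]
where $C_\lambda$ depends only on $d$, $M$, $T$ and $\lambda$. Thus $D\leq C_\lambda(t_2-t_1)$ on this interval. Take $\tau=\ell m_0/(2C_\lambda)$. Then \eqref{small mass} gives $m\leq3m_0/4$ on $[t_\ast,t']$, so $t'=t_2$ by continuity. Finally,
\[G(t_\ast,y_\ast)=G(t_2,y_\ast)+D(t_2)\leq h(t_2)+C_\lambda(t_2-t_1).\qedhere\]
\end{proof}

The function $h$ is bounded by \eqref{close}. Apply Lemma \ref{maximum} with $t_1$ and $t_2$ taken from a sequence which realizes $\liminf_{t\to T}h$. This shows that $\limsup_{t\to T}h\leq\liminf_{t\to T}h$, so $h$ has a limit. Since $\lambda$ is arbitrary, \eqref{close} implies that $U(t,y_0)$ has a limit, for every $y_0$. Therefore $U(t,\cdot)$ converges locally uniformly to a convex function $U_T$, with no passage to a subsequence.

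By Lemma \ref{tight}(i), every sequence $t\to T$ has a subsequence along which $\mu_t$ converges against bounded continuous functions. By \eqref{hessian}, the projection of any such limit to the $x_1$-axis is $\frac12U_T''$. The same argument applies in every direction. Hence all these limits have the same one dimensional projections, and so the same Fourier transform. This proves Theorem \ref{main 1}.

\section{The finite concentration property}

After a scaling and a translation in time, $u$ is defined on $[-1,0)$ and blows up at time $0$. Let $H^\sigma_k$ be the space with norm $\|(1-\partial_k^2)^{\sigma/2}w\|_{L^2(\R^d)}$. We call a hyperplane $\{x_k=y\}$ \emph{light} if its $\mu$-measure is less than $m_0$. For each $k$, all but finitely many of these hyperplanes are light.

Most of this section is devoted to the following statement.

\begin{prop}\label{light}
If $\{x_k=y\}$ is light, there is $\theta\in C_c^\infty(\R)$, equal to $1$ near $y$, such that
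\[\theta(x_k)u\in L^q([-1,0))\cap L^2\big([-1,0);H^{1/2}_k\big).\]
\end{prop}

We may take $k=1$ and $y=0$. Write $S_s=\{|x_1|\leq s\}$, and fix $r\in(0,1)$ with $\mu(S_{3r})<m_0$. Put
\[I_n=[-2^{-n},-2^{-n-1}],\qquad e(t)=|t|\big(1+\|\partial_1u(t)\|_{L^2(S_{2r})}\big),\qquad e_n^2=\int_{I_n}e(t)^2\frac{dt}{|t|}.\]

\begin{lem}\label{gradient}
We have $\sum_ne_n^2<\infty$. Moreover, there is $n_0$ such that $\|u\|_{L^q(I_n\times S_{2r})}\leq\eps$ for all $n\geq n_0$.
\end{lem}

\begin{proof}
Take a smooth $\eta(x_1)$ with $1_{S_{2r}}\leq\eta\leq1_{S_{3r}}$, and let $\phi''=\eta^4$. By Theorem \ref{main 1}, $\mu_t(S_{3r})\leq m_0$ on some interval $[t_1,0)$. By \eqref{virial} and \eqref{slab 3},
\[V_\phi'(t)\geq2\int_{t_1}^t\|\eta^2\partial_1u\|_2^2-C\quad\mbox{for }t\in[t_1,0).\]
Integrate in $t$. Since $V_\phi$ is bounded by Lemma \ref{tight}, we get
\[\int_{t_1}^0|t|\,\|\eta^2\partial_1u\|_2^2\,dt<\infty.\]
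This is the first claim. By the Cauchy--Schwarz inequality it also implies that $\int_{I_n}\|\eta^2\partial_1u\|_2\,dt\to0$. The second claim now follows from \eqref{slab 1}.
\end{proof}

The error produced by a cut-off in $x_1$ has size $e_n$ on $I_n$, and we only know that $(e_n)$ is square summable. We therefore use a cut-off in phase space, for which the errors from different dyadic intervals are almost orthogonal.

Let $r\leq s<s'\leq2r$ and $\delta=(s'-s)/4$. We choose the following smooth functions on $\R$, all with values in $[0,1]$.
\begin{itemize}
\item $\chi$ is a mollification, at scale $\delta/2$, of the indicator function of an interval. It equals $1$ on $[-s,s]$ and is supported in $[-s-\delta,s+\delta]$.
\item $\tilde\chi$ is of the same kind. It equals $1$ on $[-s-3\delta,s+3\delta]$ and is supported in $[-s',s']$.
\item $F=F_0(\cdot/\delta)$, where $F_0$ is fixed, equals $1$ on $[-1/2,1/2]$ and is supported in $[-1,1]$.
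\end{itemize}
The symbol $C_\delta$ stands for a constant of the form $C\delta^{-\kappa}$. Here $C$ and $\kappa$ may depend on $u$ and $r$, but not on $s$, $s'$ or time.

Put $p=-i\partial_1$ and
\[X=x_1-2tp=e^{it\Delta}x_1e^{-it\Delta},\qquad A=F(2tp)\chi(X),\]
and define
\[\psi=\chi(x_1)u,\qquad\tilde\psi=\tilde\chi(x_1)u,\qquad z=A\tilde\psi.\]
Then $e^{-it\Delta}z=F(2tp)\chi(x_1)e^{-it\Delta}\tilde\psi$. Differentiating in $t$, and writing $F_1(\xi)=\xi F'(\xi)$, we find $\cL z=f_1+f_2+f_3$, where
\[f_1=-A\big(\tilde\chi|u|^{q-2}u\big),\qquad f_2=A[\Delta,\tilde\chi]u,\qquad f_3=\frac it\,F_1(2tp)\chi(X)\tilde\psi.\]
Let $P_N$, $N=1,2,4,\dots$, be an inhomogeneous Littlewood--Paley decomposition in the variable $x_1$.

\begin{lem}\label{operators}
For $t\in[-1,0)$,
\begin{gather}
\|f_1(t)\|_{q'}\leq C(d)\|u(t)\|_{L^q(S_{s'})}^{q-1},\label{op 1}\\
\|f_2(t)\|_2+|t|\,\|f_3(t)\|_2+\|z(t)-\psi(t)\|_2\leq C_\delta e(t).\label{op 2}
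\end{gather}
Moreover,
\begin{equation}\label{op 3}
\sum_N\|P_N(f_2+f_3)\|^2_{L^1([-1,0);L^2)}\leq C_\delta.
\end{equation}
\end{lem}

\begin{proof}
The operator $F(2tp)$ is a convolution in $x_1$, and the $L^1$ norm of its kernel does not depend on $t$ or $\delta$. Next,
\[\chi(X)=e^{ix_1^2/4t}\chi(-2tp)e^{-ix_1^2/4t},\]
and $\chi$ is an average of indicator functions of intervals. By the $L^{q'}$ boundedness of the Hilbert transform, the norm of $\chi(X)$ on $L^{q'}$ is at most $C(d)$. This gives \eqref{op 1}.

Write $\chi(y)=\int\hat\chi(\sigma)e^{i\sigma y}d\sigma$, so that $\int(1+\sigma^2)|\hat\chi|\leq C_\delta$. We use the identity
\begin{equation}\label{Weyl}
e^{i\sigma X}=e^{it\sigma^2}e^{-2it\sigma p}e^{i\sigma x_1}.
\end{equation}
Dropping the factor $e^{it\sigma^2}$ changes $A$ by an operator of norm at most $C_\delta|t|$ on $L^2$. Call the resulting operator $A_0$. The Fourier transform of $A_0w$ in $x_1$ is
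\[\int e^{-i\xi x_1}F(2t\xi)\chi(x_1-2t\xi)\,w\,dx_1,\]
and the integrand vanishes unless $|x_1|\leq s+2\delta$. So $A_0$ annihilates $[\Delta,\tilde\chi]u=2\tilde\chi'\partial_1u+\tilde\chi''u$. This function has $L^2$ norm at most $C_\delta e(t)/|t|$, and the bound on $f_2$ follows.

By \eqref{Weyl} again,
\[\|(e^{i\sigma X}-e^{i\sigma x_1})\tilde\psi\|_2\leq C|t|\big(\sigma^2\|\tilde\psi\|_2+|\sigma|\,\|\partial_1\tilde\psi\|_2\big).\]
Since $\chi(x_1)\tilde\psi=\psi$, this gives $\|\chi(X)\tilde\psi-\psi\|_2\leq C_\delta e(t)$. Also $|F(\xi)-1|+|F_1(\xi)|\leq C|\xi|/\delta$, so
\[\|F(2tp)\psi-\psi\|_2+\|F_1(2tp)\psi\|_2\leq C_\delta|t|\,\|\partial_1\psi\|_2\leq C_\delta e(t).\]
These two estimates complete the proof of \eqref{op 2}.

By \eqref{op 2} and Lemma \ref{gradient}, $\|f_2\|_{L^1L^2}\leq C_\delta$. So the part of \eqref{op 3} involving $f_2$ follows from Minkowski's inequality. The Fourier transform of $f_3(t)$ is supported in $\{\delta/2\leq2|t\xi_1|\leq\delta\}$. Hence, if $J_N$ is the set of $t\in[-1,0)$ for which $P_Nf_3(t)\neq0$, the sets $J_N$ have bounded overlap and $\int_{J_N}dt/|t|\leq C_\delta$. Therefore
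\[\sum_N\Big(\int\|P_Nf_3\|_2\,dt\Big)^2\leq C_\delta\sum_N\int_{J_N}e(t)^2\frac{dt}{|t|}\leq C_\delta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{light}]
Put $t_0=-2^{-n_0}$ and $b_n=\|u\|_{L^q(I_n\times S_{s'})}$, so that $b_n\leq\eps$ for $n\geq n_0$. For an integer $n_1>n_0$, let
\[\Gamma(s)=\|u\|_{L^q([t_0,-2^{-n_1}]\times S_s)}.\]
This number is finite. The argument has three steps.

\medskip
\noindent{\bf Step 1.} We claim that
\begin{equation}\label{iteration}
\Gamma(s)\leq C_1\eps^{q-2}\,\Gamma(s')+C_\delta,
\end{equation}
where $C_1$ depends only on $d$, and $C_\delta$ does not depend on $n_1$.

Apply \eqref{Str} on $I_n$ to the equation
\[\cL(\psi-z)=-\chi|u|^{q-2}u+[\Delta,\chi]u-f_1-f_2-f_3.\]
Both $\inf_{I_n}e$ and $\int_{I_n}e\,dt/|t|$ are at most $Ce_n$. Thus \eqref{op 1} and \eqref{op 2} give
\begin{equation}\label{difference}
\|\psi-z\|_{L^q(I_n)}\leq C(d)\eps^{q-2}b_n+C_\delta e_n.
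\end{equation}

Next write $z=z_1+z_2$, where $\cL z_1=f_1$, $z_1(t_0)=0$ and $\cL z_2=f_2+f_3$. Since $q\geq2$, the Littlewood--Paley inequality, \eqref{Str} and \eqref{op 3} give
\begin{equation}\label{z2}
\|z_2\|_{L^q([t_0,0))}^2\leq C\sum_N\|P_Nz_2\|_{L^q([t_0,0))}^2\leq C_\delta.
\end{equation}
To estimate $z_1$, split its Duhamel integral according to the intervals $I_m$. For $n_0\leq m\leq n$, the contribution of $I_m$ to $\|z_1\|_{L^q(I_n)}$ is at most
\[C(d)\,2^{-(n-m)/q}\|f_1\|_{L^{q'}(I_m)}.\]
For $n-m\leq1$ this is \eqref{Str}. For $n-m\geq2$ the distance between the two intervals is comparable to $2^{-m}$. The bound then follows from the dispersive estimate $\|e^{it\Delta}\|_{L^{q'}\to L^q}\leq C|t|^{-2/q}$ and H\"older's inequality in time. By \eqref{op 1},
\begin{equation}\label{z1}
\|z_1\|_{L^q(I_n)}\leq C(d)\eps^{q-2}\sum_{m=n_0}^n2^{-(n-m)/q}b_m.
\end{equation}

Take the $\ell^q$ norms of \eqref{difference} and \eqref{z1} over $n_0\leq n<n_1$, using Young's inequality for sequences and $\ell^2\subset\ell^q$. Then add \eqref{z2}. Since $\psi=u$ on $S_s$, we obtain \eqref{iteration}.

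\medskip
\noindent{\bf Step 2.} By the choice of $\eps$, \eqref{iteration} gives
\[\Gamma(s)\leq\frac12\Gamma(s')+C(s'-s)^{-\kappa},\qquad r\leq s<s'\leq2r.\]
Let $\beta^\kappa=2/3$, $s_0=3r/2$ and $s_{i+1}=s_i+\frac r2(1-\beta)\beta^i$. Iterating along this sequence, we get
\[\Gamma(3r/2)\leq2^{-i}\Gamma(2r)+C\sum_{l\geq0}(3/4)^l\]
for every $i$. Let $i\to\infty$ and then $n_1\to\infty$. It follows that
\begin{equation}\label{Lq}
u\in L^q([t_0,0)\times S_{3r/2}).
\end{equation}

\medskip
\noindent{\bf Step 3.} Now fix $s=r$ and $s'=3r/2$. By \eqref{op 1} and \eqref{Lq}, $f_1\in L^{q'}([t_0,0))$. Since $q'\leq2$, the Littlewood--Paley and Minkowski inequalities give
\[\sum_N\|P_Nf_1\|_{L^{q'}([t_0,0))}^2<\infty.\]
Apply \eqref{Str} to each $P_Nz$ and use \eqref{op 3}. We get
\begin{equation}\label{sup}
\sum_N\sup_{t_0\leq t<0}\|P_Nz(t)\|_2^2<\infty.
\end{equation}
Separating the frequencies above and below $1/|t|$, we have
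\[\|\psi\|_{H^{1/2}_1}^2\leq C|t|\,\|\psi\|_{H^1_1}^2+\frac C{|t|}\|\psi-z\|_2^2+C\sum_{N\leq1/|t|}N\|P_Nz\|_2^2.\]
The first two terms are at most $Ce(t)^2/|t|$, which is integrable. The integral of the last term over $[t_0,0)$ is bounded by a multiple of \eqref{sup}. Thus $\psi\in L^2([t_0,0);H_1^{1/2})$. Since $u$ is bounded in $H^1$ on $[-1,t_0]$, the proposition holds with $\theta=\chi$.
\end{proof}

We need two more known results. The first is the local smoothing estimate \cite{KPV}: for $\vartheta\in C_c^\infty(\R)$,
\[\|\vartheta(x_k)e^{it\Delta}w\|_{L^2([-1,0];H_k^{1/2})}\leq C\|w\|_2.\]
By duality, for any interval $I\subset[-1,0)$,
\begin{equation}\label{smoothing 1}
\Big\|\int_Ie^{-it\Delta}\vartheta(x_k)f\,dt\Big\|_2\leq C\|f\|_{L^2(I;H_k^{-1/2})}.
\end{equation}
By the Christ--Kiselev lemma \cite{CK}, an integral operator which is bounded from $L^2_t$ to $L^q_t$, $q>2$, remains bounded when its kernel is restricted to $t'<t$. So \eqref{smoothing 1} and \eqref{Str} give
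\begin{equation}\label{smoothing 2}
\Big\|\int_{t_1}^te^{i(t-t')\Delta}\vartheta(x_k)f\,dt'\Big\|_{L^q([t_1,0))}\leq C\|f\|_{L^2([t_1,0);H_k^{-1/2})}.
\end{equation}
The second result is due to Dodson \cite{Dodson}; see also \cite{TVZ} for the uniformity of the bound.

\begin{thm}\label{Dodson}
For every $m<M_Q$ there is $B(m)<\infty$ with the following property. Every $L^2$ initial datum with mass at most $m$ generates a global solution $v$ of \eqref{NLS}, and $\|v\|_{L^q(\R\times\R^d)}\leq B(m)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main 2}]
Let $\Sigma=\{a:\mu(\{a\})\geq M_Q\}$. This set has at most $M/M_Q$ elements.

\medskip
\noindent{\bf Step 1.} Let $a\notin\Sigma$. Choose a closed box which contains $a$ in its interior, has $\mu$-measure less than $M_Q$, and has all its faces in light hyperplanes. Take a smooth cut-off
\[\zeta(x)=\prod_{k=1}^d\zeta_k(x_k),\qquad0\leq\zeta_k\leq1,\]
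which equals $1$ on the box and is supported very close to it. We can arrange that $\int\zeta^2d\mu<m$ for some $m<M_Q$. By Proposition \ref{light}, we can also arrange that there are $\theta_k\in C_c^\infty(\R)$, equal to $1$ near the closure of $\{0<\zeta_k<1\}$, with
\[\theta_k(x_k)u\in L^q([-1,0))\cap L^2([-1,0);H_k^{1/2}).\]

The function $w=\zeta u$ satisfies $\cL w+|w|^{q-2}w=f$, where
\[f=(\zeta^{q-1}-\zeta)|u|^{q-2}u+(\Delta\zeta)u+2\sum_k\zeta_k'(x_k)\Big(\prod_{l\neq k}\zeta_l(x_l)\Big)\partial_k(\theta_ku).\]
The first term vanishes outside $\bigcup_k\{0<\zeta_k(x_k)<1\}$, so it belongs to $L^{q'}([-1,0))$. The second belongs to $L^1L^2$. The $k$-th term of the sum is $\zeta_k'(x_k)$ times an element of $L^2([-1,0);H_k^{-1/2})$. By \eqref{Str}, \eqref{smoothing 1} and \eqref{smoothing 2}, the integral $\int^0e^{-it\Delta}f\,dt$ converges in $L^2$, and
\[\omega(t_1):=\Big\|\int_{t_1}^te^{i(t-t')\Delta}f\,dt'\Big\|_{L^q([t_1,0))}\to0\quad\mbox{as }t_1\to0.\]

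\medskip
\noindent{\bf Step 2.} By Theorem \ref{main 1}, $\|w(t_1)\|_2^2\leq m$ for $t_1$ close to $0$. Let $v$ be the solution of \eqref{NLS} with $v(t_1)=w(t_1)$, and put $D(t)=\|w-v\|_{L^q([t_1,t])}$. This is a continuous function on $[t_1,0)$, and \eqref{Str} gives
\[D(t)\leq\omega(t_1)+C\big\||v|^{q-2}(w-v)\big\|_{L^{q'}([t_1,t])}+CD(t)^{q-1}.\]
By Theorem \ref{Dodson}, we can cut $[t_1,0)$ into intervals on each of which $C\|v\|_{L^q}^{q-2}\leq1/4$, and the number of these intervals is bounded in terms of $m$ and $d$. On such an interval, with left endpoint $t'$, H\"older's inequality gives
\[D(t)\leq2\omega(t_1)+2CB(m)^{q-2}D(t')\]
as long as $CD(t)^{q-2}\leq1/4$. If $\omega(t_1)$ is small enough, induction and continuity show that $D\leq C(m)\omega(t_1)$ on all of $[t_1,0)$.

Hence $w\in L^q([t_1,0))$, and so $|w|^{q-2}w\in L^{q'}([t_1,0))$. By Duhamel's formula and Step 1, $w(t)$ converges in $L^2$ as $t\to0$.

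\medskip
\noindent{\bf Step 3.} We have shown that $u(t)$ converges in $L^2_{loc}(\R^d\setminus\Sigma)$. The limit $u^\ast$ satisfies $\|u^\ast\|_2^2\leq M$. Together with Lemma \ref{tight}(i), this gives (i), where $a_1,\dots,a_L$ are the points of $\Sigma$. It also shows that $\mu=|u^\ast|^2dx$ outside $\Sigma$, which is (ii).

It remains to show that $\Sigma$ is not empty. This follows from Theorem \ref{known}. Indeed, by Lemma \ref{tight}(i) the points $x(t)$ stay bounded as $t$ approaches the blow up time, and by Theorem \ref{main 1} each of their limit points belongs to $\Sigma$.
\end{proof}

\end{document}
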